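# An integral character formula for arbitrary Lie groups

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We extend the integral character formula of Schmid and Vilonen [SV2, Theorem 3.8] from reductive groups to all Lie groups. The extended formula expresses the character of every irreducible unitary representation of trace class as an absolutely convergent integral over a cycle in a complex coadjoint orbit. For nilpotent groups it is Kirillov's formula. For reductive groups it is the formula of Schmid and Vilonen.

We begin with the nilpotent case, in notation that will serve throughout. Let $G$ be a real Lie group with countably many components, and $\mathfrak g$ its Lie algebra. Let $\mathfrak u$ be the open set of $X\in\mathfrak g$ such that all eigenvalues of $\operatorname{ad}X$ lie in the strip $|\operatorname{Im}z|<\pi$. If $X\in\mathfrak u$ acts on a subquotient $V$ of $\mathfrak g$, put
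$$J_V(X)=\det\nolimits_V\frac{\sinh(\operatorname{ad}X/2)}{\operatorname{ad}X/2}>0 .$$
For a unitary representation $\pi$ and $\phi\in C_c^\infty(\mathfrak u)$, define
$$\pi[\phi]=\int_{\mathfrak g}\phi(X)J_{\mathfrak g}(X)^{1/2}\pi(\exp X)\,dX,\qquad \hat\phi(\xi)=\int_{\mathfrak g}\phi(X)e^{\xi(X)}dX\quad(\xi\in\mathfrak g_{\mathbb C}^*).\tag{1.1}$$
One says that $\pi$ is of *trace class* if $\pi(f)$ is a trace class operator for every $f\in C_c^\infty(G)$. In that case $\phi\mapsto\operatorname{tr}\pi[\phi]$ is the character of $\pi$ on the Lie algebra. If $G$ is connected nilpotent and $\pi$ is irreducible, Kirillov's formula reads
$$\operatorname{tr}\pi[\phi]=\frac1{(2\pi i)^NN!}\int_C\hat\phi\,\sigma^N .\tag{1.2}$$
Here $C\subset i\mathfrak g^*$ is a coadjoint orbit, $2N$ its dimension, and $\sigma$ its symplectic form.

Kirillov proposed (1.2) as a universal formula [Ki], but real orbits do not suffice even for $SL(2,\mathbb R)$. Rossmann's remedy [R2] is to let $C$ be a cycle, with bounded real part, in a complex coadjoint orbit. For reductive groups, Schmid and Vilonen identified this cycle with a characteristic cycle.

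Now let $G$ be arbitrary. It need not be connected, algebraic, unimodular, or of type I. Let $\pi$ be an irreducible unitary representation of trace class. We construct a cycle $C$, fibered over a homogeneous space $Y=G/B$, and an immersion $\xi$ of $C$, with bounded real part, into a complex coadjoint orbit $\Omega$. We prove that
$$\operatorname{tr}\pi[\phi]=\frac1{(2\pi i)^NN!}\int_C\widehat{P_y\phi}\,(\xi)\ \xi^*\sigma^N\qquad(\phi\in C_c^\infty(\mathfrak u)),\tag{1.3}$$
with absolute convergence. The factor $P_y$, $y\in Y$, is an explicit Jacobian. **If $\Omega$ has maximal dimension, $P_y$ can be omitted, and (1.2) holds as it stands.** In general it cannot be omitted: for the trivial representation of the $ax+b$ group, $C$ is a point and $P_y=J_{\mathfrak g}^{1/2}$.

The construction also applies to representations that are not of trace class. For these, (1.3) holds as an iterated integral whenever $\pi[\phi]$ has a trace. We show that $\pi$ is of trace class exactly when $C$ has polynomial growth. Theorem 3.9 contains the full statement. It concerns unitary representations and the neighborhood $\exp\mathfrak u$ of the identity; we do not treat the fixed point formula of [SV2].

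The main difficulty is absolute convergence. The integrand of (1.3) is not positive, and the fibers of $C$ degenerate as $y$ leaves compact subsets of $Y$. The existence of a trace therefore does not obviously bound the size of $C$. We overcome this with a uniform estimate on the conormal variety of a flag manifold, Proposition 6.3.

Section 2 describes $\pi$ in terms of inducing data, and section 3 constructs the cycle and states the theorem. Sections 4 and 5 establish the formula as an iterated integral. Section 6, which uses no representation theory, proves the uniform estimate. Section 7 deduces convergence.

## 2. Inducing data

From now on $\pi$ is an irreducible unitary representation of $G$ with the following property.

**(2.1)** *Every neighborhood of the identity supports a function $f\in C_c(G)$ such that $\pi(f)$ is a nonzero Hilbert–Schmidt operator.*

Representations of trace class satisfy (2.1). If (2.1) fails, no $\phi$ of small support gives a nonzero trace class operator $\pi[\phi]$, so there is no character near the identity to compute.

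The next proposition is a form of Mackey's analysis, as used by Duflo for algebraic groups [D2]. Condition (2.1) replaces the usual regularity assumptions on orbits.

**2.2 Proposition.** *There are a closed subgroup $B$, a unitary representation $\rho$ of $B$ with $\pi\cong\operatorname{Ind}_B^G\rho$, and $B$-stable ideals $\mathfrak k\subset\mathfrak z\subset\mathfrak n$ of $\mathfrak b$, with the following properties.*

*a) The ideal $\mathfrak n$ acts nilpotently on $\mathfrak g$, and $\mathfrak b/\mathfrak n$ is reductive. The ideals $\mathfrak z$ and $\mathfrak k$ consist of the elements of $\mathfrak n$ on which $d\rho$ is scalar, respectively zero. The algebra $\mathfrak n/\mathfrak k$ is Heisenberg or of dimension at most one, and its center is $\mathfrak z/\mathfrak k$.*

*b) The restriction of $\rho$ to the identity component $B^0$ is a finite multiple $\nu\rho_0$ of an irreducible representation.*

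*c) If $X\in\mathfrak u$ and $\exp X\in B$, then $X\in\mathfrak b$.*

*d) If $\xi\in\mathfrak g^*_{\mathbb C}$ agrees with $d\rho$ on $\mathfrak z$, then $\{X\in\mathfrak g_{\mathbb C}:\xi([X,\mathfrak z])=0\}=\mathfrak b_{\mathbb C}$.*

*Proof.* Consider pairs $(H,\rho)$ such that $H$ is closed, $\pi\cong\operatorname{Ind}_H^G\rho$, and $\rho(f)$ is a nonzero Hilbert–Schmidt operator for some $f\in C_c(H)$. One such pair is $(G,\pi)$. Let $\mathfrak n$ be the largest ideal of $\mathfrak h$ acting nilpotently on $\mathfrak g$. It contains $[\mathfrak h,\operatorname{rad}\mathfrak h]$, so $\mathfrak h/\mathfrak n$ is reductive. Define $\mathfrak z$ and $\mathfrak k$ as in a).

Suppose there is an $H$-stable subspace $\mathfrak a$ with $\mathfrak z\subsetneq\mathfrak a\subset\mathfrak n$ and $[\mathfrak a,\mathfrak a]\subset\mathfrak k$. Then $\rho\circ\exp$ is a representation of the vector group $\mathfrak a/\mathfrak k$. Let $\epsilon$ be a finite measure on $i(\mathfrak a/\mathfrak k)^*$ in its spectral class. As a vector of $\mathcal H_\rho\otimes\overline{\mathcal H}_\rho$, the operator $\rho(f)$ has a nonzero spectral measure, absolutely continuous with respect to $\epsilon\times\epsilon$. This measure is supported on the closed set of pairs $(ga,a)$ with $g\in\operatorname{supp}f$. By Fubini's theorem some orbit $Ha$ has positive $\epsilon$-measure, and by irreducibility it has full measure.

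The imprimitivity theorem now gives $\rho\cong\operatorname{Ind}_{H'}^H\rho'$, where $H'$ is the stabilizer of $a$ and $d\rho'$ equals $a$ on $\mathfrak a$. In the induced model, $\rho(f)$ has the operator valued kernel $\rho'(f_{g,g'})$, where $f_{g,g'}(b)$ is $f(gbg'^{-1})$ times a positive continuous function. Some value of this kernel is a nonzero Hilbert–Schmidt operator. Thus $(H',\rho')$ is another such pair, and $\mathfrak z'\supset\mathfrak a$.

Since $\dim\mathfrak z$ increases, the process stops at a pair $(B,\rho)$. The center of $\mathfrak n/\mathfrak k$ is then $\mathfrak z/\mathfrak k$, of dimension at most one. Moreover $\mathfrak n/\mathfrak k$ is at most two-step nilpotent, since otherwise the next to last nonzero term of its lower central series would furnish an $\mathfrak a$. This proves a).

Statements c) and d) follow by descending the chain of subgroups. For $X\in\mathfrak h\cap\mathfrak u$, the equation $\exp(X)a=a$ implies $Xa=0$. For $X\in\mathfrak h_{\mathbb C}$, the equation $\xi([X,\mathfrak a])=0$ also means $Xa=0$. The reverse inclusion in d) holds because $[\mathfrak b,\mathfrak z]\subset\mathfrak k$.

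Finally, take $f$ as in (2.1), supported in a set $U$ with $U^{-1}U\subset\exp\mathfrak u$. By c), each function $f_{g,g'}$ on $B$ is supported in one coset of $B^0$. Hence $\rho(C^*(B^0))$ contains a nonzero compact operator, and $\rho|_{B^0}$ has an irreducible subrepresentation of finite multiplicity. So $\rho$ is induced from the stabilizer of the corresponding isotypic subspace. Replacing $B$ by this open subgroup gives b) and preserves the other statements. ∎

We next decompose $\rho_0$. Let $E_1$ be the set of forms in $i(\mathfrak n/\mathfrak k)^*$ that agree with $d\rho$ on $\mathfrak z$. It is an affine symplectic space. Fix $v_0\in E_1$ and let $\mathfrak r$ be its stabilizer in $\mathfrak b/\mathfrak k$. Then $\mathfrak r$ and $\mathfrak n/\mathfrak k$ span $\mathfrak b/\mathfrak k$ and intersect in $\mathfrak z/\mathfrak k$. Being a central extension of a reductive algebra, $\mathfrak r$ is a direct sum $\mathfrak s\oplus\mathfrak c$, with $\mathfrak s$ semisimple and $\mathfrak c$ at most two-step nilpotent. We identify $\mathfrak s$ with $\mathfrak b/\operatorname{rad}\mathfrak b$ and write $p:\mathfrak b\to\mathfrak s$ for the projection.

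Lift $\rho_0$ to the simply connected group of $\mathfrak r\ltimes\mathfrak n/\mathfrak k$. By the Stone–von Neumann theorem it factors as $\tau\otimes\varpi_2\otimes\varpi_1$. Here $\varpi_1$ is the Schrödinger–Weil representation attached to $E_1$. The factor $\varpi_2$ is the representation attached to a flat coadjoint orbit $E_2\subset i\mathfrak c^*$. The factor $\tau$ is an irreducible unitary representation of the simply connected group of $\mathfrak s$.

Put $E=E_1\times E_2$ and $2m=\dim E$, and let $\operatorname{Op}$ denote Weyl quantization on $E$. Then
$$\rho_0(\exp X)=\tau(\exp pX)\otimes\exp(i\operatorname{Op}q_X)\qquad(X\in\mathfrak b),\tag{2.3}$$
where $q_X$ is a real polynomial on $E$ of degree at most two. For $X\in\mathfrak n$ we have $iq_X(v_1,v_2)=v_1(X)$. For $X\in\mathfrak r$, the function $iq_X$ is a quadratic form in $v_1-v_0$ plus $v_2(X_{\mathfrak c})$.

Define $\Phi:E\to i\mathfrak b^*$ by $\Phi(v)(X)=iq_X(v)$. This moment map identifies $E$ with a coadjoint orbit, on which $\operatorname{rad}\mathfrak b$ acts transitively. The description of $q_X$ gives
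$$|v|\le \text{const}\cdot\bigl(1+\|\Phi(v)|_{\ker p}\|\bigr)^2 .\tag{2.4}$$
We write $A_X$ for the linear part of the Hamiltonian vector field of $q_X$. It is the action of $X$ on $(\mathfrak n/\mathfrak z)^*$, extended by zero along $E_2$.

The group $B$ preserves $\Phi(E)$ and the class of $\tau$. Indeed, after multiplication by an element of $\exp\mathfrak n$, any $b\in B$ fixes $v_0$. It then normalizes $\mathfrak s$ and $\mathfrak c$ and preserves the classes of $\rho_0$ and $\varpi_1$, hence also those of $\tau$ and $\varpi_2$.

## 3. The integral formula

Earlier formulas for non-reductive groups use real orbits. Duflo treated solvable groups, with a Jacobian depending on the orbit [D1]. Khalgui studied groups with cocompact radical [Kh1], and proved Kirillov's formula for Duflo's representations attached to closed tempered orbits of maximal dimension [Kh2]. Khalgui and Torasso carried this further for almost algebraic groups [KT]. Complex cycles were used for reductive groups by Rossmann [R2], Schmid and Vilonen [SV2], and Harris and Oshima [HO]. The theorem below needs neither a hypothesis on the group nor one on the orbit.

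We recall the semisimple theory from [R2] and [SV2, §3]. Let $\mathcal B$ be the flag variety of $\mathfrak s_{\mathbb C}$, of complex dimension $n$, and $\mu:T^*\mathcal B\to\mathfrak s_{\mathbb C}^*$ the moment map. A Cartan involution of $\mathfrak s$ and a linear form $\lambda$ on the universal Cartan algebra determine the twisted moment map and a closed two-form,
$$\mu_\lambda=\mu+\lambda_x,\qquad\sigma_\lambda=\sigma_0+\kappa_\lambda .\tag{3.1}$$
The function $x\mapsto\lambda_x$ and the form $\kappa_\lambda$ are pulled back from $\mathcal B$ and are linear in $\lambda$. In [SV2], $\sigma_0$ and $\kappa_\lambda$ are written $-\sigma$ and $\pi^*\tau_\lambda$.

For a Borel–Moore $2n$-cycle $Z$ with complex coefficients on the conormal variety $\mu^{-1}(i\mathfrak s^*)$, put
$$\theta(Z,\lambda)(\phi)=\frac1{(2\pi i)^nn!}\int_Z\hat\phi(\mu_\lambda)\,\sigma_\lambda^n\qquad(\phi\in C^\infty_c(\mathfrak s)).\tag{3.2}$$
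We use the following known facts.

(i) The map $(x,\mu_\lambda)$ identifies $T^*\mathcal B$ with the complex manifold $\tilde\Omega_\lambda$ of pairs $(x,\eta)$ such that $\eta$ restricts to $\lambda$ on the Borel subalgebra $x$. The form $\sigma_\lambda$ becomes holomorphic. The map $\mu_\lambda$ restricts to a symplectic isomorphism from a dense Zariski open subset onto a coadjoint orbit $\Omega_\lambda$ of dimension $2n$.

(ii) For a nilpotent orbit $O$, the restriction of $\sigma_0$ to $\mu^{-1}(O)$ is the pullback of the symplectic form of $O$ [SV1, 8.19].

(iii) The integral (3.2) converges absolutely and is holomorphic in $\lambda$ [SV2, 3.7]. It defines an invariant eigendistribution, hence a locally integrable function. On each component of the regular set of a Cartan subalgebra, this function is $\sum_{w\in W}d_we^{w\lambda}/\prod_{\alpha>0}\alpha$, with constants $d_w$ independent of $\lambda$ [R2, L].

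(iv) If $\lambda$ is regular, every invariant eigendistribution with infinitesimal character $\lambda$ has the form (3.2) [R2].

The set $\mu(|Z|)$ is a closed union of real nilpotent orbits. We call such an orbit *maximal* if it is open in $\mu(|Z|)$. We write $\beta_O$ for the Liouville measure of $O$.

By Harish-Chandra's theorems [HC1, HC2], $\tau$ is of trace class, and its character on the Lie algebra extends to an invariant eigendistribution $\theta_\tau$ on $\mathfrak s$; see [SV2, §2]. Let $\lambda$ be the unique parameter of its infinitesimal character such that $\operatorname{Re}\lambda$ is dominant and $\operatorname{Im}\lambda$ is dominant for the roots orthogonal to $\operatorname{Re}\lambda$.

**3.3 Proposition.** *There is a cycle $Z$ with $\theta_\tau=\theta(Z,\lambda)$ and the following properties.*

*a) Every automorphism of $\mathfrak s$ preserving the class of $\tau$ preserves $Z$ and $\lambda$.*

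*b) If $O$ is maximal in $\mu(|Z|)$ and $\dim O=2d$, then $\mu$ maps the measure $\frac1{(2\pi i)^nn!}\binom nd\sigma_0^d\kappa_\lambda^{n-d}$ on $Z\cap\mu^{-1}(O)$ to $c_O\beta_O$, with $c_O>0$.*

We prove this in §4. When $\tau$ factors through a linear group, the proof identifies $Z$ with a rational multiple of a characteristic cycle.

To spread $Z$ over $G/B$ with bounded real part, we must choose the Cartan involutions carefully. Fix an inner product on $\mathfrak g$ with $|[X,X']|\le|X|\,|X'|$, and use it to normalize Lebesgue measures. For $y=gB\in Y=G/B$, transport the data of §2 by $\operatorname{Ad}g$. This gives $\mathfrak b_y,\mathfrak k_y,\mathfrak s_y,Z_y,E_y$, independent of the choice of $g$.

**3.4 Lemma.** *There are Cartan involutions of the $\mathfrak s_y$, depending smoothly on $y$, and inner products on the $E_y$ compatible with the symplectic forms, such that*
$$|pX|\le C_0|X|,\qquad\|A_X\|\le C_0|X|\qquad(X\in\mathfrak b_y).$$
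*Here $\mathfrak s_y$ carries the norm defined by the Killing form and the Cartan involution, and $C_0$ is independent of $y$.*

*Proof.* We use Mostow's decomposition [M]. Let $\mathfrak l$ be either $\operatorname{ad}\mathfrak s_y$, acting on $V=\mathfrak s_y$, or the symplectic algebra of the translation space $V$ of $E_y$. The inner products of the required kind form a closed totally geodesic submanifold of the space of all inner products on $V$. The nearest point projection $g\mapsto\bar g$ onto it is smooth.

We have $g=\bar g(e^{2R}\cdot,\cdot)$, with $R$ symmetric and orthogonal to $\mathfrak l$. For $L\in\mathfrak l$, the squared Hilbert–Schmidt norm $\|e^{tR}Le^{-tR}\|^2_{\bar g}$ is convex in $t$. Its derivative at zero is $2\operatorname{tr}(R[L,L^*])=0$. Hence $\|L\|_{\bar g}\le\|L\|_g$.

Now take for $g$ the inner product induced from $\mathfrak g$ on $\mathfrak s_y$, or on $(\mathfrak n_y/\mathfrak z_y)^*$, extended orthogonally along $E_2$. For this inner product, $X$ acts with operator norm at most $|X|$. ∎

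Let $\mathfrak b_y^\perp\subset\mathfrak g^*$ be the annihilator of $\mathfrak b_y$, and embed $\mathfrak b_y^*$ in $\mathfrak g^*$ as its orthogonal complement. Let $C$ be the cycle fibered over $Y$ with fiber $\nu\,Z_y\times E_y\times i\mathfrak b_y^\perp$, and define
$$\xi:C\to\mathfrak g^*_{\mathbb C},\qquad\xi(z,v,\upsilon)=\mu_\lambda(z)\circ p+\Phi(v)+\upsilon .\tag{3.5}$$
Here $\mu_\lambda$ is formed with the Cartan involution of Lemma 3.4. By that lemma, $\operatorname{Re}\xi$ is bounded.

We discard the closed subset where $\mu_\lambda(z)\notin\Omega_\lambda$. This does not change integrals against $\sigma_\lambda^n$, since a holomorphic form of top degree vanishes on any real submanifold of a proper complex subvariety.

Put $r=\dim Y$ and $N=r+m+n$. Let $dy$ be the density defined by the quotient norms on $T_yY=\mathfrak g/\mathfrak b_y$. Let $d\upsilon$ be Lebesgue measure divided by $(2\pi)^r$, and $dv$ Liouville measure divided by $(2\pi)^m$. For disconnected $G$, a complex coadjoint orbit means an orbit of the group generated by $\operatorname{Ad}G$ and $\operatorname{Int}\mathfrak g_{\mathbb C}$.

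**3.6 Lemma.** *The map $\xi$ immerses $C$ in a complex coadjoint orbit $\Omega$ of complex dimension $2N$. With a suitable orientation of $C$,*
$$\frac{\xi^*\sigma^N}{(2\pi i)^NN!}=\frac{\sigma_\lambda^n}{(2\pi i)^nn!}\,dv\,d\upsilon\,dy .$$

*Proof.* The moment map $(\eta,v)\mapsto\eta\circ p+\Phi(v)$ identifies $\Omega_\lambda\times E_{\mathbb C}$ with a coadjoint orbit $\Omega_B$ of $\mathfrak b_{\mathbb C}$. Let $\xi\in\mathfrak g_{\mathbb C}^*$ restrict to a point of $\Omega_B$. By 2.2d), $\mathfrak z_{\mathbb C}\cdot\xi=\mathfrak b_{\mathbb C}^\perp$. So all orbits of $\exp\mathfrak z_{\mathbb C}$ in $\xi+\mathfrak b_{\mathbb C}^\perp$ are open, and there is only one. Thus all such $\xi$ lie in one orbit $\Omega$.

Its tangent space has a filtration
$$\mathfrak b_{\mathbb C}^\perp\ \subset\ \mathfrak b_{\mathbb C}\cdot\xi\ \subset\ T_\xi\Omega,\tag{3.7}$$
whose first two terms are each other's symplectic orthogonals. The graded pieces are $\mathfrak b_{\mathbb C}^\perp$, $T\Omega_B$ and $(\mathfrak g/\mathfrak b)_{\mathbb C}$. The form $\sigma$ induces the symplectic form on the middle piece and, up to sign, the natural pairing between the outer pieces. A tangent vector of $C$ lying over $X\in\mathfrak g/\mathfrak b$ maps to $X\cdot\xi$ modulo $\mathfrak b_{\mathbb C}\cdot\xi$. Taking the top exterior power gives the formula. ∎

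Let $D_y$ be the orthogonal projection of $\mathfrak g$ onto $\mathfrak k_y$, minus the projection onto the orthogonal complement of $\mathfrak b_y$. Define
$$P_y(X)=\exp\Bigl(\tfrac12\operatorname{tr}\Bigl(D_y\log\frac{\sinh(\operatorname{ad}X/2)}{\operatorname{ad}X/2}\Bigr)\Bigr)\qquad(X\in\mathfrak u).\tag{3.8}$$
These functions form a bounded subset of $C^\infty(\mathfrak u)$. On $\mathfrak b_y\cap\mathfrak u$ we have $P_y=(J_{\mathfrak k_y}/J_{\mathfrak g/\mathfrak b_y})^{1/2}$.

Finally, let $\beta=\sum\beta_O$, summed over the maximal orbits in $\mu(|Z|)$. Let $\beta_\pi$ be the image of $d\beta(\eta)\,dv\,d\upsilon\,dy$ under $\eta\circ p+\Phi(v)+\upsilon$. It is a positive measure carried by finitely many real coadjoint orbits.

**3.9 Theorem.** *Let $G$ be a Lie group and $\pi$ an irreducible unitary representation satisfying (2.1).*

*a) Formula (1.3) holds for every $\phi\in C_c^\infty(\mathfrak u)$ such that $\pi[\phi]$ is of trace class. The integral is taken first along the fibers of $C\to Y$ and then over $Y$, and each of these integrations converges absolutely.*

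*b) The following conditions are equivalent:*

1. *$\pi$ is of trace class;*
2. *$\int_C(1+|\xi|)^{-M}\,|\xi^*\sigma^N|<\infty$ for some $M$;*
3. *$\int(1+|\xi|)^{-M}\,d\beta_\pi<\infty$ for some $M$.*

*Under these conditions, the integral (1.3) converges absolutely on $C$ for all $\phi\in C^\infty_c(\mathfrak u)$.*

*c) If $\Omega$ has maximal dimension, $P_y$ may be replaced by $1$.*

In condition 2, the multiplicities of $C$ are counted with their absolute values.

## 4. The semisimple case

We regard $i\mathfrak s^*\cong\mathfrak s$ as a real Poisson manifold. For a nilpotent element $e$, let $S_e$ be a Slodowy slice, viewed as a Euclidean space with origin $e$. It is transversal to all orbits it meets. It inherits a Poisson structure whose leaves are the components of its intersections with orbits [Sl, GG].

The slice carries dilations $\delta_u$, $u>0$. They are diagonal in an orthonormal basis, with eigenvalues $u^a$, where $a\ge1$ and $2a\in\mathbb Z$. The point $\delta_us$ is conjugate to the multiple $us\in i\mathfrak s^*$, and $\delta_u$ multiplies symplectic forms by $u$. Every nilpotent element of $S_e$ other than $e$ has an orbit of larger dimension. For $e=0$, the slice is $i\mathfrak s^*$ and $\delta_u$ is scalar multiplication.

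Suppose $s_0\in S_e$ is conjugate to a nilpotent element $e'$. Weinstein's splitting theorem and the uniqueness of the transverse structure [We, §2] give a Poisson isomorphism
$$\Psi(w,s)=g(w,s)\cdot s\tag{4.1}$$
from a neighborhood of $(0,e')$ in $\mathbb R^{2b}\times S_{e'}$ onto a neighborhood of $s_0$ in $S_e$. Here $\mathbb R^{2b}$ has its standard symplectic form. The map $g$, with values in $\operatorname{Int}\mathfrak s$, can be taken analytic: both theorems are proved by composing Hamiltonian flows, which can be chosen analytic and lift to $\operatorname{Int}\mathfrak s$.

For any $Z$ and $\lambda$, expansion of (3.2) gives
$$\theta(Z,t\lambda)(\phi)=\sum_{k\ge0}t^ku_k(\hat\phi).$$
The $u_k$ are invariant tempered distributions on $i\mathfrak s^*$, supported in $\mu(|Z|)$. By (iii), $\theta(Z,t\lambda)(X)=t^n\theta(Z,\lambda)(tX)$. Hence $u_k$ has the homogeneity of the Liouville measure of a nilpotent orbit of dimension $2(n-k)$. This is the expansion of Barbasch and Vogan [BV].

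The next lemma and the positivity argument after it are close to results of Rossmann [R3]; compare also [SV3]. We include proofs because we need singular parameters and groups with infinite center.

**4.2 Lemma.** *If $\lambda$ is regular and $O$ is maximal in $\mu(|Z|)$, then not all $u_k$ vanish near $O$. In particular, $\theta(Z,\lambda)$ determines $Z$.*

*Proof.* Let $e\in O$ and $2d=\dim O$. Over $O$, the cycle $Z$ is a homogeneous bundle. Its fiber $Z_e$ is a nonzero cycle of top dimension $2(n-d)$ in $\mu^{-1}(e)$.

Let $\tilde S_t\subset\tilde\Omega_{t\lambda}$ be the inverse image of the complexified slice at $e$. These manifolds form a trivial smooth fiber bundle over $t\in\mathbb R$, and $\tilde S_0$ retracts onto $\mu^{-1}(e)$ [Sl]. So $Z_e$ deforms to a cycle $Z_{e,t}$ in $\tilde S_t$ with nonzero homology class. For $t>0$, $\tilde S_t$ is a smooth affine symplectic variety of dimension $2(n-d)$. By the algebraic de Rham theorem there is a polynomial $f_2$ on the slice, which we may take $\delta$-homogeneous, with
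$$\int_{Z_{e,t}}f_2\,\sigma^{n-d}=c\,t^l,\qquad c\ne0 .$$

In a chart (4.1) of $i\mathfrak s^*$ at $e$, put $f=f_1(w)f_2(s)$, cut off in $s$ away from $e$. Here $f_1$ is a bump function with nonzero integral. Extend $f$ to a function $\tilde f$ on the complexified chart, using an extension of $f_1$ whose $\bar\partial$ vanishes to infinite order on $\mathbb R^{2d}$. Up to a constant, $\sum t^ku_k(f)$ is the Taylor series of $I(t)=\int_Z\tilde f(\mu_{t\lambda})\sigma^n_{t\lambda}$.

Because of the form of (4.1), the complexified chart identifies the relevant part of $\tilde\Omega_{t\lambda}$ with an open subset of $\mathbb C^{2d}\times\tilde S_t$, smoothly in $t$. There the cycle of integration is within $O(t)$ of $\mathbb R^{2d}\times Z_{e,t}$. Join the two by short geodesics. The resulting chain has bounded volume, and on it $d(\tilde f\sigma^n)=\bar\partial\tilde f\wedge\sigma^n=O(t^\infty)$. By Stokes' theorem, $I(t)=c't^l+O(t^\infty)$ with $c'\ne0$. ∎

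*Proof of Proposition 3.3.* We move to a regular parameter by the translation principle. Let $\gamma$ be the sum of the positive roots and $V$ the irreducible module of highest weight $\gamma$. The parameter $\lambda'=\lambda+\gamma$ is regular. Let $\theta'$ be the character of the summand of $\tau\otimes V$ with generalized infinitesimal character $\lambda'$. It is an invariant eigendistribution, and
$$\theta'=D(\operatorname{ch}_V\cdot\,\theta_\tau)\tag{4.3}$$
for an invariant differential operator $D$ with constant coefficients. By (iv) and Lemma 4.2, $\theta'=\theta(Z',\lambda')$ for a unique $Z'$.

Write the numerator of $\theta_\tau$ locally as $\sum_{\zeta\in W\lambda}a_\zeta e^\zeta$, with polynomials $a_\zeta$. By dominance, $\zeta+\gamma'=w\lambda'$, with $\gamma'$ a weight of $V$, forces $\zeta=w\lambda$ and $\gamma'=w\gamma$. So $\theta'$ has numerator $\sum_wa_{w\lambda}e^{w\lambda'}$. By (iii), the $a_\zeta$ are constant and $\theta(Z',\lambda)=|W_\lambda|\,\theta_\tau$, where $W_\lambda$ is the stabilizer of $\lambda$.

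Put $Z=Z'/|W_\lambda|$. Statement a) follows from the uniqueness of $\lambda$ and $Z'$. If $\tau$ factors through a linear group, [SV2, Theorem 3.8] shows that $Z'$ is the characteristic cycle of a sheaf with character $\theta'$.

For b), consider the expansion of $\theta(Z,t\lambda)$, and let $U$ be the complement of $\mu(|Z|)\setminus O$. By (ii), the $u_k$ with $k<n-d$ vanish on $U$, and $u_{n-d}$ is the measure in b). By (4.3), each term in the expansion of $\theta'$ arises from finitely many $u_k$ by differential operators. Lemma 4.2 therefore shows that some $u_k$ is nonzero on $U$. Take the least such $k$. It suffices to prove that $u_k$ is a positive measure on $U$. For then invariance makes it a positive multiple of $\beta_O$, and homogeneity forces $k=n-d$.

Let $a\in C_c^\infty(U)$, and let $\phi$ be the Schwartz function with $\hat\phi=a$. With a cutoff $\chi$ of small support, equal to $1$ near $0$, put
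$$R_t=\int\chi(tX)\phi(X)\tau(\exp tX)\,dX .$$
Then
$$0\le t^n\operatorname{tr}(R_tR_t^*)=\theta(Z,t\lambda)(\phi_t),\qquad\phi_t(X)=\int\chi_1(tX,tX')\,\phi(X*_tX')\,\overline{\phi(X')}\,dX' .$$
Here $X*_tX'=t^{-1}\log(\exp tX\exp tX')$. The function $\chi_1$ collects cutoffs and Jacobians; it is smooth, has small support, and equals $1$ at the origin.

On the support of the integrand, $|X|$ is bounded by a multiple of $|X*_tX'|+|X'|$, and all derivatives of $X*_tX'$ are polynomially bounded. So $\phi_t$ is smooth up to $t=0$, with values in the Schwartz space. The Fourier transforms of its Taylor coefficients are bidifferential expressions in $a$ and $\bar a$, the first being $|a|^2$. In particular they are supported in $U$.

On the support of $\phi_t$, where $|tX|$ is bounded, (iii) bounds each $t$-derivative of $\theta(Z,t\lambda)$ by a polynomial times the tempered function $|\prod\alpha|^{-1}$. We may therefore expand termwise:
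$$0\le t^ku_k(|a|^2)+O(t^{k+1}).$$
Thus $u_k(|a|^2)\ge0$ for all $a$, and $u_k$ is a positive measure on $U$. ∎

## 5. Induction

We first compute the character of $\rho_0$, then induce it to $G$.

**5.1 Lemma.** *The representation $\rho_0$ is of trace class. For $f\in C_c^\infty(\mathfrak b\cap\mathfrak u)$,*
$$\operatorname{tr}\int_{\mathfrak b}f\,J^{1/2}_{\mathfrak b/\mathfrak k}\,\rho_0(\exp X)\,dX=\frac1{(2\pi i)^nn!}\int_{Z\times E}\hat f\bigl(\mu_\lambda\circ p+\Phi(v)\bigr)\,\sigma_\lambda^n\,dv,$$
*with absolute convergence.*

*Proof.* By the description of $q_X$, the image of $U(\mathfrak b_{\mathbb C})$ contains the Weyl algebra of $E_1$, hence that of $E_2$, hence also $d\tau(U(\mathfrak s_{\mathbb C}))\otimes1$. Harish-Chandra's bound on multiplicities of $K$-types [HC1] gives a positive element of $d\tau(U(\mathfrak s_{\mathbb C}))$ with trace class inverse. Multiplying by a power of the harmonic oscillator, we obtain $u\in U(\mathfrak b_{\mathbb C})$ such that $d\rho_0(u)$ has trace class inverse. The identity $\rho_0(f_0)=d\rho_0(u)^{-1}\rho_0(u*f_0)$, for $f_0\in C_c^\infty(B^0)$, proves the first assertion. The same argument applies to the second factor in (2.3).

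Write the Hamiltonian vector field of $q_X$ as $v\mapsto Av+b$, and put
$$R=\Bigl(\frac{\tanh(A/2)}{A/2}\Bigr)^{1/2},\qquad L_Xv=Rv+\frac{R-1}{A}\,b .$$
Both are analytic in $X\in\mathfrak b\cap\mathfrak u$. Mehler's formula [Hö] says that $\exp(i\operatorname{Op}q_X)$ has Weyl symbol $\det\cosh(A/2)^{-1/2}e^{iq_X(L_Xv)}$. The inhomogeneous case follows from the homogeneous one by translation if $A$ is invertible, and then in general by continuity. Note that $\det\cosh(A/2)^{1/2}\det R=J_{\mathfrak n/\mathfrak z}^{1/2}$.

The operators $\operatorname{Op}(e^{-\epsilon|v|^2})$ are uniformly bounded and tend strongly to $1$ as $\epsilon\to0$. Changing variables by $L_X$ therefore gives
$$\operatorname{tr}\int fJ_{\mathfrak n/\mathfrak z}^{1/2}\exp(i\operatorname{Op}q_X)\,dX=\lim_{\epsilon\to0}\int_E\int_{\mathfrak b}f(X)e^{-\epsilon|L_X^{-1}v|^2}e^{\Phi(v)(X)}\,dX\,dv=\int_E\hat f(\Phi(v))\,dv .$$
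For the last step, the $X$-derivatives of the amplitude are bounded uniformly in $v$ and $\epsilon\le1$. By (2.4), the inner integral decreases rapidly in $v$, uniformly in $\epsilon$.

Apply this identity to $fJ_{\mathfrak s}^{1/2}\langle\tau(\exp pX)e_j,e_j\rangle$, and sum over an orthonormal basis $e_j$ of smooth vectors. Since $J_{\mathfrak b/\mathfrak k}=J_{\mathfrak s}J_{\mathfrak n/\mathfrak z}$, the required trace equals $\int_E\operatorname{tr}\tau[f_v]\,dv$, where $f_v=p_*(fe^{\Phi(v)})$. By (2.4) and integration by parts along $\ker p$, $f_v$ decreases rapidly in $v$ in every seminorm of $C_c^\infty(\mathfrak s)$. This justifies the interchange of sum and integral and gives absolute convergence. Now apply Proposition 3.3. ∎

*Proof of Theorem 3.9a).* Let $F_\phi(y)\,dy$ be the integral along the fiber on the right of (1.3). By Lemma 3.6 and Fourier inversion in $\upsilon$,
$$F_\phi(y)=\frac\nu{(2\pi i)^nn!}\int_{Z_y\times E_y}\bigl(P_y\phi|_{\mathfrak b_y}\bigr)^{\wedge}\bigl(\mu_\lambda\circ p+\Phi(v)\bigr)\,\sigma_\lambda^n\,dv .\tag{5.2}$$

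Realize $\pi$ on half-densities on $Y$ with values in the bundle defined by $\rho$. By Lemma 5.1, the kernel of $\pi[\phi]$ is smooth in local trivializations, with values in the trace class. We compute it at $(y,y)$.

By 2.2c), the $X\in\mathfrak u$ with $\exp(-X)y=y$ are those in $\mathfrak b_y$. At such an $X$, the map $X\mapsto\exp(-X)y$ has transversal Jacobian $e^{-c/2}J_{\mathfrak g/\mathfrak b_y}(X)$, where $c=\operatorname{tr}_{\mathfrak g/\mathfrak b_y}\operatorname{ad}X$. The element $\exp X$ acts on the half-densities at $y$ by $e^{-c/2}$. The two exponentials cancel, so the kernel on the diagonal is
$$\int_{\mathfrak b_y}\phi\,J_{\mathfrak g}^{1/2}J^{-1}_{\mathfrak g/\mathfrak b_y}\,\rho_y(\exp X)\,dX=\int_{\mathfrak b_y}\phi\,P_y\,J^{1/2}_{\mathfrak b_y/\mathfrak k_y}\,\rho_y(\exp X)\,dX .$$
Its trace is $F_\phi(y)$, by Lemma 5.1.

For $\chi\in C_c^\infty(Y)$, the operator $\chi\,\pi[\phi]$ has a compactly supported smooth kernel with values in the trace class. Hence it is of trace class, and
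$$\operatorname{tr}\bigl(\chi\,\pi[\phi]\bigr)=\int_Y\chi F_\phi\,dy .\tag{5.3}$$
If $\pi[\phi]$ itself is of trace class, the supremum over $|\chi|\le1$ gives
$$\int_Y|F_\phi|\,dy\le\|\pi[\phi]\|_1 .\tag{5.4}$$
Letting $\chi$ increase to $1$ in (5.3) proves the assertion. ∎

*Proof of Theorem 3.9c).* The restriction $P$ of $P_{eB}$ to $\mathfrak b$ defines an invariant holomorphic germ on $(\mathfrak b/\mathfrak n)_{\mathbb C}$. Let $\eta\in\mathfrak s_{\mathbb C}^*$ be regular semisimple, with stabilizer $\mathfrak t$. Let $\xi$ extend $\zeta=\eta\circ p+\Phi(v_0,v_2)$. By the proof of Lemma 3.6, the orbit of $\xi$ has dimension $2N$, which is maximal. So its stabilizer $\mathfrak g(\xi)\subset\mathfrak b_{\mathbb C}$ is abelian [DV].

On $\mathfrak g(\xi)$, the filtration (3.7) therefore gives $J_{\mathfrak g}=J^2_{\mathfrak g/\mathfrak b}J_{\mathfrak b/\mathfrak k}$, that is, $P=1$. Since $\mathfrak z_{\mathbb C}\cdot\xi=\mathfrak b_{\mathbb C}^\perp$, the stabilizer of $\zeta$ lies in $\mathfrak g(\xi)+\mathfrak z_{\mathbb C}$. Modulo $\mathfrak k$, it contains $\mathfrak t$ and the stabilizer $\mathfrak c_0\subset\mathfrak c$ of $v_2$. By invariance and analyticity, $P=1$ on $\mathfrak b_0\cap\mathfrak u$, where $\mathfrak b_0/\mathfrak k=\mathfrak s+\mathfrak c_0+\mathfrak n/\mathfrak k$.

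Moving $v$ along $E_2$ translates $\Phi(v)$ through the annihilator of $\mathfrak b_0$. By Fourier inversion, (5.2) depends only on the restriction of $P_y\phi$ to $\mathfrak b_{0,y}$. So $P_y$ can be omitted. ∎

## 6. Cells in the nilpotent cone

We cover the nilpotent cone by Poisson charts of unit size with uniform bounds. The recursion through Slodowy slices was suggested by the descent arguments of Waldspurger and DeBacker for $p$-adic groups; see [De]. In this section and the next, $K$ denotes a constant that may change from line to line.

A *cell* in $S_e$ is an analytic Poisson open embedding
$$\psi:(-2,2)^{2a}\times S'\to S_e$$
such that $\psi(w,s)$ is conjugate to $s$. Here $S'$ is an open ball about the origin of some slice $S_{e'}$. The *core* of $\psi$ is the image of $[-1,1]^{2a}\times S'$. "Definable" refers to the o-minimal structure $\mathbb R_{\rm an}$ [vdDM].

**6.1 Lemma.** *There is a countable family of cells in $i\mathfrak s^*$ with the following properties.*

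*a) The cores cover the nilpotent cone, and the images have bounded overlap.*

*b) Only finitely many pairs $(a,S')$ occur, and the cells belong to finitely many definable families.*

*c) The derivatives $D_s\psi$ and $D^2\psi$ are uniformly bounded.*

*Proof.* We prove the statement for every $S_e$, by descending induction on the dimension of the orbit of $e$. We replace c) by the following condition: if $u\ge1$ and the image of $\delta_u^{-1}\psi$ meets the unit ball, then
$$\|D_w(\delta_u^{-1}\psi)\|^2,\quad\|D_s(\delta_u^{-1}\psi)\|,\quad\|D^2(\delta_u^{-1}\psi)\|\ \le\ K/u .\tag{6.2}$$
For $e=0$ this implies c).

Let $\Sigma$ be the compact set of nilpotent $s\in S_e$ with $|s|\le1\le|\delta_2s|$. Cover $\Sigma$ by finitely many sets $\Psi(U')$. Here $\Psi$ is a chart (4.1), analytic near $\overline U$, and $U'\Subset U$ are concentric balls of radius less than $1$, with $e\notin\Psi(\overline U)$. The induction hypothesis applies to the slices $S_{e'}$ occurring in these charts.

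For such a chart, a dyadic number $u\ge u_0$, a point $w_0\in\mathbb Z^{2b}$, and a cell $\psi'$ of the family for $S_{e'}$, put
$$\gamma(w_1,w_2,s)=\bigl(u^{-1/2}(w_0+w_1),\ \delta_u^{-1}\psi'(w_2,s)\bigr),\qquad w_1\in(-2,2)^{2b}.$$
Keep those $\gamma$ whose image meets $U'$. By (6.2) for $\psi'$, this image has diameter at most $Ku^{-1/2}$. It therefore lies in $U$, provided $u_0$ is large. Set $\psi=\delta_u\circ\Psi\circ\gamma$. The map $\gamma$ divides symplectic forms by $u$ and $\delta_u$ multiplies them by $u$, so $\psi$ is a cell.

The cores of these cells cover all the sets $\delta_u\Sigma$, $u\ge u_0$. The remaining nilpotent elements form a bounded set, which we cover by the identity map of one ball. For fixed $u$ and $\Psi$, the overlap is bounded by induction. The sets $\delta_u\Psi(U)$ also have bounded overlap. This proves a), and b) is clear from the construction.

The chain rule gives (6.2) for $\psi$ at its own scale $u$. If $\delta_{u'}^{-1}\psi$ meets the unit ball, then $u/u'\le K$, because $e\notin\Psi(\overline U)$. Hence $\|\delta_{u/u'}\|\le Ku/u'$, which gives (6.2) at the scale $u'$. For the identity cell, (6.2) follows from $\|\delta_u^{-1}\|\le1/u$. ∎

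Now let $E=\mathbb R^{2m}$, with its standard symplectic form $\omega_E$. Consider maps $h=(h_1,\dots,h_k)$ on $i\mathfrak s^*\times E$ of the form
$$h_l(\eta,v)=-i\eta(X_l)+q_l(v),$$
where $X_l\in\mathfrak s$ and $q_l$ is a real polynomial of degree at most two. Call $h$ *controlled* if
$$|X_l|\le C_0,\qquad\|D^2q_l\|\le C_0,\qquad|\{h_l,h_{l'}\}|\le|h| .$$
No bound is imposed on the linear and constant terms of the $q_l$.

**6.3 Proposition.** *Let $O'\subset\overline O$ be real nilpotent orbits, with $\dim O=2d$. Let $\alpha$ be a smooth form on $\mathcal B$ of degree $2n-2j$. There is a constant $K$ such that, for all controlled $h$ and all $T>0$,*
$$\int_{(\mu^{-1}(O')\times E)\,\cap\,\{|h|\le T\}}|\sigma_0^j\wedge\alpha|\,dv\ \le\ K\,T^{j-d}\,(\beta_O\times dv)\{|h|\le KT\}.$$
*The integral is taken over the smooth $2n$-dimensional part of $\mu^{-1}(O')$.*

*Proof.* If $h$ is controlled, so is $T^{-1}h(T\eta,T^{1/2}v)$. By homogeneity we may assume $T=1$. Below, "bounded" means bounded independently of $h$ and of the cell.

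*Reduction to boxes.* Multiply the cells of Lemma 6.1 by the integral translates of $(-2,2)^{2m}$, and include the coordinates of $E$ in $w\in\mathbb R^{2a}$. On each resulting cell, $D_sh$ and $D^2h$ are bounded. So $D_wh$ differs by a bounded amount from a constant linear map $L$.

Put $|w|_L^2=|w|^2+|Lw|^2$, and tile $\mathbb R^{2a}$ by cubes $\Delta$ of diameter $1/2$ for this norm. Retain those $\Delta$ for which $\Delta\times S'$ meets both the core and the set $\{|h|\le1\}$. Each retained box $\Delta\times S'$ lies in the cell, and $|h|\le K$ on it.

If the cell meets $O'$, then the center of $S'$ lies in $\overline O$. By transversality $S'$ meets $O$. Hence the $(\beta_O\times dv)$-measure of the box is at least a fixed multiple of $\operatorname{vol}\Delta$. In view of the bounded overlap, it suffices to prove
$$\int_\Gamma|\sigma_0^j\wedge\alpha\wedge\omega_E^m|\le K\operatorname{vol}\Delta,\tag{6.4}$$
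where $\Gamma$ is the part of $\mu^{-1}(O')\times E$ over one box.

By (ii), the sum of the real symplectic forms of $O'$ and $E$ pulls back to $\Gamma$ as $\omega+\omega_S$. Here $\omega$ is the standard form on $\mathbb R^{2a}$ and $\omega_S$ is the form on $O'\cap S'$. For reasons of degree, the form in (6.4) is a constant multiple of $(\omega+\omega_S)^{j+m}\wedge\alpha$. So it is enough to treat forms
$$\omega^{a-b}\wedge\gamma,\qquad\gamma=\omega_S^c\wedge\alpha .\tag{6.5}$$

*Tame forms.* We fix a finite list of bounded semi-algebraic functions. It consists of the coordinates of a real algebraic embedding of $\mathcal B$, the linear coordinates $s_l$ on $S'$, and the coordinates of a semi-algebraic section of $\mu$ over $O'\cap S'$. This section is smooth off a null set, which we ignore. Call a form on $\Gamma$ *tame* if it is a combination, with bounded coefficient functions, of products of differentials of these functions. The form $\alpha$ is tame. So is $\omega_S$, since it is the pullback by the section of a smooth form on a compact part of $T^*\mathcal B$.

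The Hamiltonian vector field of $h_l$ lifts to a vector field $\tilde H_l$ on $\Gamma$, through the action of $X_l$ on $T^*\mathcal B$. Let $H_l$ be its component along $\mathbb R^{2a}$. Its components along $\mathcal B$ and $S'$ are bounded, and $\iota(\tilde H_l)\omega_S=\pm d_sh_l$ is a bounded combination of the $ds_{l'}$. Consequently every iterated contraction of $\gamma$ by the $\tilde H_l$ is tame.

*The Poisson bivector.* Let $\Pi=\omega^{-1}$, and let $e_1,\dots,e_{2a}$ be orthonormal for $|\cdot|_L$. We claim that at each point of the box, $\Pi$ is a combination with bounded coefficients of exterior products of pairs of the vectors $e_l$ and $H_l$.

The norm $|w|_L$ is uniformly equivalent to $(|w|^2+|D_wh\cdot w|^2)^{1/2}$. By duality, every covector $\zeta$ can be written as $\zeta_0+\zeta_1$, with $\zeta_1=\sum t_l\,d_wh_l$ and
$$|\zeta_0|+|t|\le K\Bigl(\sum\zeta(e_l)^2\Bigr)^{1/2}.$$
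For two covectors decomposed in this way,
$$\Pi(\zeta,\zeta')=\Pi(\zeta_0,\zeta_0')+\Pi(\zeta_1,\zeta')+\Pi(\zeta,\zeta_1')-\Pi(\zeta_1,\zeta_1') .$$
The middle terms are, up to sign, $\sum t_l\zeta'(H_l)$ and $\sum t'_l\zeta(H_l)$. For the last term, $\Pi(d_wh_l,d_wh_{l'})$ is the difference of $\{h_l,h_{l'}\}$ and the bracket in the variable $s$. Both are bounded on the box. Thus $|\Pi(\zeta,\zeta')|\le K\|\zeta\|\,\|\zeta'\|$, where $\|\zeta\|^2=\sum\zeta(e_l)^2+\sum\zeta(H_l)^2$. This is equivalent to the claim.

*Conclusion.* Let $w'_l$ be the coordinates dual to the $e_l$, centered in $\Delta$. Up to fixed constants,
$$\omega^{a-b}=\iota(\Pi^b)\,\omega^a,\qquad\omega^a=\operatorname{vol}\Delta\cdot dw_1'\wedge\dots\wedge dw'_{2a}.$$
Insert the expansion of $\Pi$. On forms in the $dw$, contraction by $H_l$ agrees with contraction by $\tilde H_l$. If $\deg\gamma_1+\deg\gamma_2=\dim\Gamma+1$, then
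$$\iota(\tilde H_l)\gamma_1\wedge\gamma_2=\pm\gamma_1\wedge\iota(\tilde H_l)\gamma_2 .$$
So all these contractions can be moved onto $\gamma$.

It follows that (6.5) is $\operatorname{vol}\Delta$ times a bounded combination of forms $df_1\wedge\dots\wedge df_{2n+2m}$. Each $f_l$ is either some $w'_l$ or a function from our list. The map $f=(f_l)$ has bounded image on $\Gamma$, and belongs to one of finitely many definable families. By uniform finiteness [vdDM], the number of isolated points in its fibers is bounded. The area formula now bounds $\int_\Gamma|df_1\wedge\dots\wedge df_{2n+2m}|$. This proves (6.4). ∎

## 7. Convergence

It remains to prove Theorem 3.9b). For $y\in Y$, let $h$ be the vector of coordinates of $-i(\eta\circ p+\Phi(v))$ in an orthonormal basis of $\mathfrak b_y^*$. Identify $\mathfrak s_y$ with $\mathfrak s$ so that $Z_y$ corresponds to $Z$ and the Cartan involution of Lemma 3.4 to a fixed one. This is possible because Cartan involutions are conjugate under $\operatorname{Int}\mathfrak s$, which preserves $Z$. Identify $E_y$ with $\mathbb R^{2m}$ by orthonormal symplectic coordinates.

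Then $h$ is controlled, by Lemma 3.4 and because it is a moment map. Put
$$V_y(T)=(\beta\times dv)\{|h|\le T\}.$$
By (2.4) and the homogeneity of $\beta$, there is an exponent $k_0$, independent of $y$, such that $V_y(T)=O(T^{k_0})$ for each fixed $y$. Since $\beta_\pi$ is obtained by adding Lebesgue measure in $\upsilon$, condition 3 of the theorem is equivalent to
$$\int_YV_y(T)\,dy\le KT^k\quad\text{for some }K,k\text{ and all }T\ge1 .\tag{7.1}$$

Decompose $Z$ into the pieces $Z\cap\mu^{-1}(O')$, and expand $\sigma_\lambda^n=\sum\binom nj\sigma_0^j\kappa_\lambda^{n-j}$. By (ii), only terms with $2j\le\dim O'$ occur. Call a term *principal* if $O'$ is maximal and $2j=\dim O'$. For every other term there is a maximal orbit $O$ with $O'\subset\overline O$ and $2j<\dim O$. Proposition 6.3 therefore gives the following, uniformly in $y$ and $T\ge1$.

**(7.2)** *On the part of $Z\times E$ where $|h|\le T$, every term has total variation at most $KV_y(KT)$. Every non-principal term has total variation at most $KT^{-1}V_y(KT)$.*

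*Condition 3 implies condition 2.* By Lemma 3.4, $\xi$ differs from $ih+\upsilon$ by a bounded amount. By (7.2), the part of $C$ where $|\xi|\le T$ has mass at most $KT^r\int_YV_y(KT)\,dy$. This grows polynomially, by (7.1).

*Condition 2 implies absolute convergence and condition 1.* The functions $P_y\phi$ form a bounded subset of $C_c^\infty(\mathfrak u)$, and $\operatorname{Re}\xi$ is bounded on $C$. So $\widehat{P_y\phi}(\xi)$ decreases rapidly on $C$, and (1.3) converges absolutely. In particular $F_\phi\in L^1(Y)$.

If $f\in C_c^\infty(G)$ is supported near the identity, then $\pi(f)\pi(f)^*=\pi[\phi]$ for some $\phi$. For $\chi\in C_c^\infty(Y)$ with $0\le\chi\le1$, formula (5.3) gives
$$\|\chi\,\pi(f)\|^2_{\rm HS}=\int_Y\chi^2F_\phi\,dy\le\int_Y|F_\phi|\,dy .$$
Hence $\pi(f)$ is Hilbert–Schmidt. By translation and a partition of unity, this holds for all $f\in C_c^\infty(G)$. Every test function is a finite sum of convolutions of test functions [DM], so $\pi$ is of trace class.

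*Condition 1 implies condition 3.* Choose $\phi$, supported in a small ball about $0$, such that $\hat\phi\ge0$ on $i\mathfrak g^*$ and $\hat\phi\ge1$ on the ball of radius $2$. Let $g_y$ be the Fourier transform of $\phi|_{\mathfrak b_y}$, as a function of $h$. It is the integral of $\hat\phi$ along $i\mathfrak b_y^\perp$. So $g_y\ge0$, and $g_y$ has a positive lower bound on the unit ball, independent of $y$.

For $T\ge1$ put $\phi_T(X)=T^{\dim\mathfrak g}\phi(TX)$. By the closed graph theorem, the trace norm of $\pi[\,\cdot\,]$ is a continuous seminorm on test functions. Hence (5.4) gives an integer $k\ge k_0$ with
$$\int_Y|F_{\phi_T}|\,dy\le KT^{k-1}.\tag{7.3}$$

The function integrated in (5.2), for $\phi_T$, is
$$T^r\int_{\mathfrak b_y}\phi(X)\,P_y(X/T)\,e^{\lambda_x(pX)/T}\,e^{ih(X)/T}\,dX .$$
On the support of $\phi$, the factor $P_y(X/T)e^{\lambda_x(pX)/T}$ is $1+O(T^{-1})$ in every $C^l$-norm, uniformly in $x$ and $y$. So this function equals
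$$T^r\Bigl(g_y(h/T)+O\bigl(T^{-1}(1+|h|/T)^{-k-1}\bigr)\Bigr).$$
By Proposition 3.3b), the integral of $g_y(h/T)$ against the principal terms is at least $cV_y(T)$, with $c>0$ independent of $y$ and $T$. We estimate everything else by (7.2), on dyadic shells in $|h|/T$. The result is
$$c\,V_y(T)\le T^{-r}|F_{\phi_T}(y)|+\frac KT\sum_{l\ge0}2^{-l(k+1)}V_y(2^lT).\tag{7.4}$$

Fix $T_0\ge\max(1,4K/c)$, with $K$ as in (7.4). Let $M_y$ be the supremum of $T^{-k}V_y(T)$ over dyadic $T\ge T_0$. It is finite because $k\ge k_0$. For such $T$, the last term in (7.4) is at most $\frac c2M_yT^k$. Therefore
$$\frac c2\,M_y\le\sum_{T\ge T_0\ \text{dyadic}}T^{-k}\,|F_{\phi_T}(y)| .$$
By (7.3), the right side is integrable over $Y$. This gives (7.1) and completes the proof of Theorem 3.9. ∎
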